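\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Primes in progressions to a very smooth modulus]{The Poisson law for primes in progressions to a very smooth modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the primes in a random reduced residue class modulo $q$, measured in units of $\varphi(q)\log q$, behave as a Poisson point process for almost all $y$-smooth $q\in(Q/2,Q]$, where $y$ can be as small as $(\log\log\log Q)^2$. In particular, for these moduli the least prime in a progression is exponentially distributed, and Hooley's variance conjecture holds at this scale. Under the generalized Riemann hypothesis, the same is true for almost all multiples $mq$, with $m\le(\log q)^5$, of every large modulus $q$.
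\end{abstract}

\maketitle

\section{Introduction}

Dirichlet's theorem puts infinitely many primes in every reduced class $a\Mod q$, and Linnik's theorem puts the least of them, $p(q,a)$, below a fixed power of $q$. A typical class should do far better, since by the prime number theorem the count
\[
N_q(t;a):=\pi(t\varphi(q)\log q;q,a)
\]
has mean $t+o(1)$ as $a$ varies. Little is known at this scale for an individual modulus. Erd\H{o}s \cite{Er} showed that $N_q(t;a)\ge1$ for a positive proportion of the classes. Tur\'an \cite{Tu} reached almost all classes under the generalized Riemann hypothesis (GRH), but only for $t\ge(\log q)^{1+\epsilon}$.

More is known on average over $q$. Hooley conjectured that
\[
V(N;q):=\sideset{}{^*}\sum_{a\Mod q}\Big(\psi(N;q,a)-\frac N{\varphi(q)}\Big)^2\sim N\log q,
\]
and for $q$ near $N$ this holds on average by Montgomery \cite{Mo} and Hooley \cite{Ho}. The set of moduli has been thinned to polynomial values by Br\"udern and Wooley \cite{BW}, and further by Baker and Freiberg \cite{BF}, whose sets still have more than $\exp((\log Q)^{2/3})$ members up to $Q$.

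The full distribution is predicted by the prime $k$-tuple conjecture. Following Gallagher \cite{Ga76}, Leung \cite{Le1} deduced from a uniform form of that conjecture that $N_q(t;a)$ is asymptotically Poisson, so that $p(q,a)/(\varphi(q)\log q)$ is exponentially distributed; see \cite{Le2} for the point process. The computations in \cite{Le1} depart visibly from this law for a smooth modulus. Without the conjecture, Kravitz, Woo and Xu \cite{KWX} obtained Poisson statistics for the prime values of almost all polynomials. Their proof uses Gowers uniformity, and averages over a full box of coefficients.

In this paper, we prove the Poisson law for almost all members of an extremely thin set of smooth moduli. Fix real numbers $0=t_0<t_1<\dots<t_\ell$ and integers $j_1,\dots,j_\ell\ge0$. Let $F(q)$ be the proportion of reduced classes $a\Mod q$ for which
\[
N_q(t_i;a)-N_q(t_{i-1};a)=j_i\qquad(1\le i\le\ell).
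\]
The corresponding probability for a Poisson process of rate one is
\[
F_\infty:=\prod_{i=1}^{\ell}e^{-(t_i-t_{i-1})}\frac{(t_i-t_{i-1})^{j_i}}{j_i!}.
\]
Let $\cS(Q,y)$ be the set of integers in $(Q/2,Q]$ with no prime factor exceeding $y$.

\begin{theorem}\label{thm:smooth}
As $Q\to\infty$, uniformly for $(\log\log\log Q)^2\le y\le(\log Q)^{1/4}$, we have
\[
\frac1{|\cS(Q,y)|}\sum_{q\in\cS(Q,y)}|F(q)-F_\infty|\to0.
\]
\end{theorem}

At the lower end of the range, there are fewer than $(\log Q)^{(\log\log\log Q)^2}$ moduli in the average. The theorem has the following consequences.

\begin{corollary}\label{cor:exp}
Fix $t>0$ and an integer $k\ge1$, and let $y$ be as above. For all but $o(|\cS(Q,y)|)$ moduli $q\in\cS(Q,y)$, with $N=t\varphi(q)\log q$, the following hold.
\begin{enumerate}
\item The proportion of reduced classes with $p(q,a)\le N$ is $1-e^{-t}+o(1)$.
\item The $k$-th moment of $\pi(N;q,a)$ is that of a Poisson variable of mean $t$, up to $o(1)$.
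\item $V(N;q)=(1+o(1))N\log q$.
\end{enumerate}
\end{corollary}

In particular, for any $f(Q)\to\infty$ and almost all of these moduli, almost all classes have $p(q,a)\le f(Q)\varphi(q)\log q$. To our knowledge, even this was not known under GRH.

If we do assume GRH, then every modulus is within a power of a logarithm of moduli obeying the Poisson law.

\begin{theorem}\label{thm:grh}
Assume GRH. As $M\to\infty$, uniformly for integers $q\ge1$ with $(\log q)^5\le M$, we have
\[
\frac1M\sum_{m\le M}|F(mq)-F_\infty|\to0.
\]
\end{theorem}

\begin{remark}
For $y\le\log\log Q$, the proof of Theorem \ref{thm:smooth} uses only classical results. For larger $y$, Lemma \ref{lem:small} also uses the recent theorem that there are no Landau--Siegel zeros \cite{OAI,Guo}.
\end{remark}

We do not compute the moments, and no prime tuple is counted asymptotically. Instead, write $q=rs$ with $r$ a small prime, so that each class modulo $s$ splits into $r$ classes modulo $q$. In Section \ref{sec:split}, sieve upper bounds alone show that for most $r$, the primes fall into these $r$ classes as if at random. This gives the Poisson law, provided that most classes modulo $s$ contain about the expected number of primes. The mechanism is that of R\'enyi's theorem on thinned point processes \cite{Re}. The use of many primes $r$ at once is in the spirit of Tao's entropy decrement argument \cite{Tao}.

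The proviso is the sharp form of Tur\'an's theorem, which we prove for almost all smooth $s$ in Sections \ref{sec:near} and \ref{sec:smooth}. We show that the total variance carried by a cluster of multiplicatively close moduli is almost bounded. As in Bombieri and Davenport's form of the large sieve \cite{BD}, the usual logarithm is saved because the primes form a sifted set. We then count the clusters containing a given conductor. The gain here is akin to the fact that a simplex has a very large difference body \cite{RS}.

\medskip
\noindent\textit{Notation.} We write $\E_{a\Mod q}$ for the average over reduced residues, and $[a,b]$ for the least common multiple. The letter $p$ denotes a prime. Implied constants may depend on the fixed data $t_i,j_i$, and are otherwise absolute unless subscripted.

\section{Sieve estimates in a progression to a large modulus}

We begin with an upper bound for prime tuples whose positions along a progression lie in prescribed residue classes.

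\begin{lemma}\label{lem:tuples}
Let $k,P\ge1$ and $b_1,\dots,b_k$ be integers. Suppose that $s\ge\sqrt x$, and that $H=x/s$ is large in terms of $k$ and $P$. Then the number of $(a,h_1,\dots,h_k)$ with $1\le a\le s$, with $h_i\ge0$ distinct, $h_i\equiv b_i\Mod P$, and every $a+h_is$ a prime $\le x$, is at most
\[
\varphi(s)\Big(\frac{Ck^2x}{\varphi(P)\varphi(s)\log x}\Big)^k,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Fix the $h_i<H$. By \cite[Theorem 5.7]{HR}, the number of $a$ is at most $2^{k+1}k!\,\mathfrak S\,s/(\log s)^k$ for large $s$, where $\mathfrak S$ is the singular series of $\{h_is\}$. (If $\mathfrak S=0$, there are at most $k$ values of $a$, which is negligible.) With $\Delta=\prod_{i<j}|h_i-h_j|$, we have
\[
\mathfrak S\le\Big(\frac s{\varphi(s)}\Big)^{k-1}\Big(\frac{\Delta}{\varphi(\Delta)}\Big)^k .
\]
It therefore suffices to show that, for $k\ge2$,
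\begin{equation}\label{eq:sing}
\sum_{h_1,\dots,h_k}\Big(\frac\Delta{\varphi(\Delta)}\Big)^k\le\Big(\frac{C'H\log k}{\varphi(P)}\Big)^k .
\end{equation}
The primes $p\le k^3$ and $p\mid P$ contribute a factor $O(P\log k/\varphi(P))$ to $\Delta/\varphi(\Delta)$. Let a dash restrict a product to the remaining primes, and a sum to squarefree products of them. Then
\[
\sideset{}{'}\prod_{p\mid\Delta}\Big(1-\frac1p\Big)^{-k}
\le\sum_{i<j}\ \sideset{}{'}\prod_{p\mid h_i-h_j}\Big(1-\frac1p\Big)^{-k^3/2}
\le\sum_{i<j}\ \sideset{}{'}\sum_{l\mid h_i-h_j}\frac{k^{3\omega(l)}}l .
\]
Summing the inner sum over $h_i\ne h_j$ gives at most
\[
\sideset{}{'}\sum_{l\le H}\frac{k^{3\omega(l)}}l\Big(\frac H{Pl}+1\Big)\le\frac{eH}P+O_k\big((\log H)^{k^3}\big)\le\frac{3H}P.
\]
Each other variable takes at most $3H/P$ values, and \eqref{eq:sing} follows.
\end{proof}

Taking $P=1$, we obtain for $s\ge\sqrt x$ the moment bound
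\begin{equation}\label{eq:moments}
\E_{a\Mod s}\,\pi(x;s,a)^k\ll_k1+\Big(\frac x{\varphi(s)\log x}\Big)^k,
\end{equation}
which is trivial when $x/s$ is bounded. For sifted integers, we also need concentration.

\begin{lemma}\label{lem:rough}
Let $u\ge100$ and $z=x^{1/u}\ge2$. Let $\mathcal N$ be the set of $n\le x$ with no prime factor $\le z$, and put $N_z=x\prod_{p\le z}(1-1/p)$. Suppose that $d\ge\sqrt x$ is $z$-smooth and $\varphi(d)\le N_z$. Then
\[
\E_{a\Mod d}\Big(\frac{\varphi(d)}{N_z}|\{n\in\mathcal N:n\equiv a\Mod d\}|-1\Big)^2\ll e^{-u/4}+\frac{\varphi(d)}{N_z}+x^{-1/5}.
\]
\end{lemma}

\begin{proof}
Let $P$ be the product of the primes $p\le z$ not dividing $d$. Put $H=\lfloor x/d\rfloor$ and $\mu=H\varphi(P)/P=N_z/\varphi(d)+O(1)$. For reduced $a\in[1,d]$, the count in the lemma differs by at most one from
\[
Y(a)=|\{0\le h<H:(a+hd,P)=1\}|.
\]
Let $\widetilde Y$ be the number of $0\le h<H$ with $(b+h,P)=1$, where $b$ is uniform in $\mathbb Z/P\mathbb Z$. It has mean $\mu$, and variance at most $\mu$ by Hausman and Shapiro \cite{HS}.

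Given $h,h'$, sift the numbers $(a+hd)(a+h'd)$, $1\le a\le d$, by all primes $p\le z$. The fundamental lemma \cite[Lemma 6.3]{IK}, in dimension two and with level $x^{1/4}$, gives the expected count with relative error $O(e^{-u/4})$ and remainder $O(x^{1/4}\log x)$. The expected count is $\varphi(d)$ times the probability that $(b+h)(b+h')$ is coprime to $P$. Since $H\ll\mu\log x$, summing over $h,h'$ yields
\[
\E_{a\Mod d}\,Y(a)^j=(1+O(e^{-u/4}))\,\E\,\widetilde Y^j+O(\mu^jx^{-1/5})\qquad(j=1,2).
\]
Hence $Y-\mu$ has mean square $\ll\mu+\mu^2(e^{-u/4}+x^{-1/5})$, and the lemma follows.
\end{proof}

\section{Splitting a progression by a small prime}\label{sec:split}

For $K\ge1$, we measure the irregularity of the primes modulo $s$ by
\[
D(s;K):=\frac1K\,\E_{a\Mod s}\sup_{0\le u\le K}|N_s(u;a)-u|.
\]
Put $\tau=3t_\ell$. The next proposition holds for every large modulus, smooth or not.

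\begin{proposition}\label{prop:split}
Let $0<\epsilon<1$, let $R\ge R_0(\epsilon)$ be an integer, and let $\mathcal R$ be the set of primes in $(R,2R]$. Then for every $s\ge s_0(\epsilon,R)$, we have
\[
\frac1{|\mathcal R|}\sum_{r\in\mathcal R}|F(rs)-F_\infty|\ll\epsilon+\epsilon^{-2}D(s;\tau R).
\]
\end{proposition}

\begin{proof}
Put $K=\tau R$ and $P=\prod_{r\in\mathcal R}r$, so that $P\ll\varphi(P)$. We may assume that $D(s;K)\le\epsilon^2$.

We first consider a uniformly random word $\mathbf b\in(\mathbb Z/P\mathbb Z)^k$ of length $1\le k\le2K$. Given $r\in\mathcal R$ and integers $0=k_0\le k_1\le\dots\le k_\ell\le k$, let $\phi_{r,\mathbf k}(\mathbf b)$ be the proportion of all classes $b\Mod r$ such that
\[
|\{k_{i-1}<m\le k_i: b_m\equiv b\Mod r\}|=j_i\qquad(1\le i\le\ell).
\]
With $n_i=k_i-k_{i-1}$, its mean is
\begin{equation}\label{eq:binomial}
\prod_{i=1}^\ell\binom{n_i}{j_i}r^{-j_i}\Big(1-\frac1r\Big)^{n_i-j_i}.
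\end{equation}
Call $r$ \emph{bad} for $\mathbf b$ if $\phi_{r,\mathbf k}(\mathbf b)$ differs from \eqref{eq:binomial} by more than $\epsilon$ for some $\mathbf k$. Changing one letter changes $\phi_{r,\mathbf k}$ by at most $2/r$. So by the bounded differences inequality \cite{Mc}, the prime $r$ is bad with probability at most
\[
2(2K+1)^\ell\exp\Big(-\frac{\epsilon^2r^2}{2k}\Big)\le\exp\Big(-\frac{\epsilon^2R}{5\tau}\Big).
\]
This event depends only on $\mathbf b\Mod r$, so these events are independent as $r$ varies. Hence the proportion of words with at least $L$ bad primes is at most $2^R\exp(-\epsilon^2LR/(5\tau))$.

We now transfer this to the primes. Call a reduced residue $a\in[1,s]$ \emph{regular} if $|N_s(u;a)-u|\le\epsilon K$ for all $u\le K$. All but a proportion $\epsilon$ of the residues are regular. For regular $a$, list the primes up to $x=K\varphi(s)\log s$ in its class as
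\[
a+h_1s<\dots<a+h_ks,
\]
so that $1\le k\le2K$, and let $\mathbf b(a)=(h_1,\dots,h_k)\Mod P$. Since $x/s\to\infty$ as $s\to\infty$, Lemma \ref{lem:tuples} applies. It shows that a given word of length $k$ arises from a proportion at most $(C_1K^3/P)^k$ of the residues. The proportion of $a$ which are regular and have at least $L$ bad primes is therefore at most
\[
2K\,(C_1K^3)^{2K}\,2^R\exp\Big(-\frac{\epsilon^2LR}{5\tau}\Big).
\]
This is less than $1/R$ if $L=C_2\epsilon^{-2}\log R$, with $C_2$ large in terms of $\tau$. Thus there are at most $(L+1)\varphi(s)$ pairs $(a,r)$ with $a$ regular and $r$ bad for $\mathbf b(a)$. For $R\ge R_0(\epsilon)$, they form a proportion at most $\epsilon$ of all pairs.

Finally, suppose that $a$ is regular and $r$ is not bad for $\mathbf b(a)$. The classes modulo $rs$ lying above $a$ are $a+bs$ with $b\Mod r$, and at most one of them is not reduced. The prime $a+h_ms$ lies in the class $a+bs$ exactly when $h_m\equiv b\Mod r$. Put
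\[
u_i=t_i\frac{\varphi(rs)\log(rs)}{\varphi(s)\log s}=t_i(r+O(1))\le K,\qquad k_i=N_s(u_i;a).
\]
The primes up to $t_i\varphi(rs)\log(rs)$ in our list are the first $k_i$. So the proportion of reduced classes above $a$ which are counted by $F(rs)$ is $\phi_{r,\mathbf k}(\mathbf b(a))+O(1/r)$. By regularity, $n_i/r=t_i-t_{i-1}+O(\epsilon)$, so \eqref{eq:binomial} equals $F_\infty+O(\epsilon)$. The proposition follows on averaging over $a$ and $r$.
\end{proof}

\section{The variance to neighbouring moduli}\label{sec:near}

Given $x$, let $\Pi$ be the number of primes in $(\sqrt x,x]$, and define
\[
c(\chi):=\frac1\Pi\sum_{\sqrt x<p\le x}\overline{\chi}(p),\qquad
v(f):=\sum_{\substack{\chi\Mod f\\ \text{primitive}}}|c(\chi)|^2,\qquad
\sigma(x;d)^2:=\sum_{1<f\mid d}v(f).
\]
We also put
\[
I_d(a):=\frac{\varphi(d)}\Pi|\{\sqrt x<p\le x:p\equiv a\Mod d\}|.
\]
If $d$ has no prime factor exceeding $\sqrt x$, then for $(a,d)=1$ we have
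\begin{equation}\label{eq:expand}
I_d(a)=\sum_{f\mid d}\ \sum_{\substack{\chi\Mod f\\ \text{primitive}}}c(\chi)\chi(a),
\qquad\text{so that}\qquad \E_{a\Mod d}(I_d(a)-1)^2=\sigma(x;d)^2.
\end{equation}
Any $d\le x$ has at most one such prime factor. It changes each coefficient by at most $1/\Pi$, and so changes the $L^2$ norm of $I_d-1$ by at most $\sqrt d/\Pi$. Also, by \eqref{eq:moments},
\begin{equation}\label{eq:L4}
\E_{a\Mod d}\,I_d(a)^4\ll1\qquad\text{if } d\ge\sqrt x\text{ and }\varphi(d)\le\Pi .
\end{equation}

\begin{lemma}\label{lem:grid}
Fix $K,\kappa_0\ge1$ and an integer $J\ge1$. Let $x=\kappa K\varphi(s)\log s$ with $1\le\kappa\le\kappa_0$. Then as $s\to\infty$, we have
\[
D(s;K)\ll\frac{\kappa_0}J+\kappa_0\sum_{j=1}^J\sigma(jx/J;s)+o(1).
\]
\end{lemma}

\begin{proof}
Put $u_j=j\kappa K/J$. By monotonicity, the supremum defining $D(s;K)$ is at most $\kappa K/J+\sum_j|N_s(u_j;a)-u_j|$. By the prime number theorem and the remarks above, the $j$-th term has mean $\ll u_j\sigma(jx/J;s)+o(1)$.
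\end{proof}

By \eqref{eq:L4}, the conductors dividing one modulus carry a bounded variance. The next lemma shows that the conductors of a whole cluster of moduli carry hardly more. Until the end of Section \ref{sec:proof1}, smooth means $y$-smooth.

\begin{lemma}\label{lem:cluster}
Let $x$ be large and $y\le(\log x)^{1/4}$. Let $\mathcal P$ be a set of $J$ primes $\le y$. For each $p\in\mathcal P$, let $r_p>1$ be a power of $p$, and write $r_A=\prod_{p\in A}r_p$ for $A\subseteq\mathcal P$. Let $1\le k\le J$ and $B=(2J+1)^k$. Suppose that $s\ge\sqrt x$ is smooth and that
\begin{equation}\label{eq:room}
\varphi(sr_A)\le\Pi/B^4\qquad\text{whenever }|A|\le2k.
\end{equation}
Let $\mathcal C(s)$ be the set of $f$ which divide $sr_A$ for some $A$ with $|A|\le k$. Then
\[
\sum_{f\in\mathcal C(s)}v(f)\ll\log B.
\]
\end{lemma}

\begin{proof}
Call the sum $\Sigma$. On integers coprime to $sr_{\mathcal P}$, define
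\[
G:=\sum_{f\in\mathcal C(s)}\ \sum_{\substack{\chi\Mod f\\ \text{primitive}}}c(\chi)\chi
=\sum_{|A|\le k}\ \sum_{A'\subseteq A}(-1)^{|A\setminus A'|}I_{sr_{A'}}.
\]
The identity follows from \eqref{eq:expand}, since the sum over $A'$ picks out those $f$ for which $A$ is the smallest set with $f\mid sr_A$. The right side is real and has at most $B$ terms. By orthogonality, $\Sigma$ is the mean of $G^2$ over the reduced classes modulo $sr_{\mathcal P}$. By the definition of $c(\chi)$, it is also the mean of $G$ over the primes in $(\sqrt x,x]$.

Take $u=100\log B\ll y$ in Lemma \ref{lem:rough}. Then $y\le z\le\sqrt x$ and $\Pi\le N_z\ll u\Pi$. The Cauchy--Schwarz inequality gives
\[
\Sigma^2\le\frac1\Pi\sum_{\sqrt x<p\le x}G(p)^2\ll\frac u{N_z}\sum_{n\in\mathcal N}G(n)^2.
\]
Expand $G^2$ into at most $B^2$ terms $\pm I_{d_1}I_{d_2}$. In each term, $d=[d_1,d_2]$ is one of the moduli in \eqref{eq:room}, so the mean square in Lemma \ref{lem:rough} is $O(B^{-4})$. By \eqref{eq:L4} and H\"older's inequality,
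\[
\frac1{N_z}\sum_{n\in\mathcal N}I_{d_1}(n)I_{d_2}(n)=\E_{a\Mod d}\,I_{d_1}(a)I_{d_2}(a)+O(B^{-2}).
\]
The main terms add up to $\Sigma$. Therefore $\Sigma^2\ll u(\Sigma+1)$, and the lemma follows.
\end{proof}

\section{The variance to smooth moduli}\label{sec:smooth}

Throughout this section, $x\to\infty$ and $\frac12(\log\log\log x)^2\le y\le(\log x)^{1/4}$. All estimates are uniform in $y$. Let $n$ be the number of odd primes up to $y$, and put
\[
W=\prod_{p\le y}p\le e^{2y},\qquad\rho=\frac{\varphi(W)}W,\qquad X=\frac\Pi\rho,\qquad\eta=\frac1{\log y}.
\]
We first dispose of the small conductors.

\begin{lemma}\label{lem:small}
The sum of $v(f)$ over smooth $f$ with $1<f\le x^\eta$ is $o(1)$.
\end{lemma}

\begin{proof}
Gallagher's theorem \cite{Ga70}, in the form \cite[Lemma 4.3]{MV75}, gives a constant $c>0$ such that, for $\exp(\sqrt{\log x})\le P\le x^c$,
\[
\sum_{1<f\le P}\ \sum_{\substack{\chi\Mod f\\ \text{primitive}}}\max_{x'\le x}\Big|\sum_{p\le x'}\chi(p)\log p+\delta_\chi\sum_{m\le x'}m^{\beta-1}\Big|\ll x\exp\Big(-c\frac{\log x}{\log P}\Big).
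\]
Here $\delta_\chi=0$, except that $\delta_\chi=1$ for at most one real character, whose $L$-function has a real zero $\beta>1/2$. Take $P=x^\eta$. Since $|c(\chi)|\le1$, partial summation bounds our sum by $O(y^{-c})$, plus $O(x^{\beta-1})$ if the exceptional conductor is smooth.

A smooth conductor of a real character divides $4W$. If $y\le\log\log x$, then Siegel's theorem gives $1-\beta\gg(\log x)^{-1/2}$. In general, every real zero of a real primitive character of conductor $f\ge3$ satisfies $1-\beta\gg1/\log f$ \cite{OAI,Guo}, so that $1-\beta\gg1/y$. In either case $x^{\beta-1}=o(1)$.
\end{proof}

Write $S(Z)=|\cS(Z,y)|$. For a set $A$ of odd primes $\le y$, let $S_A(Z)$ count the members of $\cS(Z,y)$ with no prime factor in $A$. Removing the power of $2$ identifies $\cS(Z,y)$ with the odd smooth numbers up to $Z$. So both functions are nondecreasing, and both count the lattice points in a simplex. Comparing with volumes gives, for $Z\ge1$,
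\begin{equation}\label{eq:simplex}
S_A(Z)\ge\frac{(\log Z)^{n-|A|}}{(n-|A|)!\prod_{p\notin A}\log p},\qquad
S(Z)\le\frac{(\log Z+2y)^n}{n!\prod_p\log p},
\end{equation}
where the products run over odd primes $p\le y$. It follows that for real $d\ge1$ and $Z>1$,
\begin{equation}\label{eq:ratio}
1-\frac{n(\log d+2y)}{\log Z}\le\frac{S(Z/d)}{S(Z)}\le\exp\Big(-\frac{n(\log d-2y)}{\log Z}\Big).
\end{equation}

Let $\cS^*(Z)$ be the set of multiples of $W$ in $\cS(Z,y)$. It has $S(Z/W)$ members $q$, and each satisfies $\varphi(q)=\rho q$. Thus if $q\in\cS^*(Xe^{-T})$, an average class modulo $q$ contains $\asymp e^T$ primes up to $x$.

\begin{proposition}\label{prop:variance}
Uniformly for $T\ge1$, we have
\[
\mathcal V(T):=\frac1{S(X)}\sum_{q\in\cS^*(Xe^{-T})}\sigma(x;q)^2\ll T^{-1/3}+o(1).
\]
\end{proposition}

\begin{proof}
Write $\sigma(q)=\sigma(x;q)$. Since
\[
S(X)\mathcal V(T)=\sum_{f>1\text{ smooth}}v(f)\,S\big(Xe^{-T}/[f,W]\big),
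\]
the function $\mathcal V$ is nonincreasing. By \eqref{eq:L4}, we have $\sigma(q)\ll1$ for smooth multiples $q$ of $W$ in $[\sqrt x,X]$, so that $\mathcal V(1)\ll1$. Let $T_0$ be a large constant. We shall show that
\begin{gather}
\mathcal V(T)-\mathcal V(1.1T)\ll T^{-1/3}\qquad(T_0\le T\le y^2),\label{eq:low}\\
\mathcal V(y^2)=o(1).\label{eq:high}
\end{gather}
The proposition then follows by summing \eqref{eq:low} along a geometric progression.

\medskip
\noindent\emph{Proof of \eqref{eq:low}.} Let $\mathcal P$ consist of the $J$ primes up to $\sqrt T$. Let $r_p$ be the least power of $p$ with $r_p\ge e^{T/10}$, so that $r_p\le\sqrt Te^{T/10}$. Put $Z=Xe^{-T}$. Multiplication by $r_p$ maps $\cS^*(Z/r_p)$ into $\cS^*(Z)$. By \eqref{eq:ratio}, the number of moduli missed by this map is at most
\[
S(X)-S(Z/(Wr_p))\ll\frac{ny^2}{\log X}S(X)\ll\frac{S(X)}y.
\]
Therefore, for each $p\in\mathcal P$,
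\begin{align*}
\mathcal V(T)-\mathcal V(1.1T)&\le\mathcal V(T)-\mathcal V(T+\log r_p)\\
&=\frac1{S(X)}\sum_{s\in\cS^*(Z/r_p)}\big(\sigma(sr_p)^2-\sigma(s)^2\big)+O\Big(\frac1y\Big).
\end{align*}
Now sum over $p$. Altogether, $O(S(X)\log T)$ values of $s$ occur. Each has $\sqrt x\le s\le Ze^{-T/10}$, so that $\varphi(sr_A)\le\Pi Te^{-0.9T}$ for $|A|\le2$. Hence Lemma \ref{lem:cluster} applies with $k=1$. The sets $\{f:f\mid sr_p,\ f\nmid s\}$ are disjoint as $p$ varies, so
\[
\sum_{p\in\mathcal P}\big(\sigma(sr_p)^2-\sigma(s)^2\big)\ll\log T,
\]
and every term is nonnegative. We obtain $\mathcal V(T)-\mathcal V(1.1T)\ll(\log T)^2/J+1/y$, which gives \eqref{eq:low}.

\medskip
\noindent\emph{Proof of \eqref{eq:high}.} Put $L=2\log y$. By the upper bound in \eqref{eq:ratio}, only $O(S(X)/y)$ members of $\cS^*(Xe^{-y^2})$ have a prime power divisor exceeding $X^{L/n}$. We discard them. By Lemma \ref{lem:small}, it remains to show that
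\begin{equation}\label{eq:goal}
\sum_{f\in\mathcal F}v(f)S(X/f)=o(S(X)),
\end{equation}
where $\mathcal F$ is the set of smooth $f\in(x^\eta,Xe^{-y^2}]$ with no prime power divisor exceeding $X^{L/n}$.

Split $\mathcal F$ into $O(\log\log x)$ parts on which $T\le\log(X/f)<2T$, where $y^2\le T\le\log X$, and fix one part. Let $\mathcal P$ consist of all odd primes up to $y$, and put
\[
k=\lfloor y^{2/3}\rfloor,\qquad U=\frac{\eta T}{2n},\qquad Z=Xe^{-3kU}.
\]
Then $U\gg y$ and $kU=o(T)$. Let $r_p$ be the largest power of $p$ with $r_p\le e^U$, so that $\log r_p\ge U/2$. Every $s\in\cS(Z,y)$ has $s\ge\sqrt x$, and for $|A|\le2k$ we have
\[
sr_A\le Xe^{-kU}\le\Pi(2n+1)^{-4k}.
\]
So Lemma \ref{lem:cluster} gives
\begin{equation}\label{eq:upper}
\sum_{s\in\cS(Z,y)}\ \sum_{f\in\mathcal C(s)}v(f)\ll S(X)\,k\log y.
\end{equation}

We count how often a given $f$ from our part occurs on the left. The odd primes with $r_p\nmid f$ contribute at most $nU\le\frac12\eta\log x$ to $\log f$. Every other prime contributes at most $(L/n)\log x$. Since $\log f>\eta\log x$, the number $n_1$ of $p\in\mathcal P$ with $r_p\mid f$ satisfies
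\[
n_1\ge\frac{\eta n}{2L}-1\gg\frac y{(\log y)^3}.
\]
Choose a set $A$ of $k$ such primes, a divisor $r$ of $r_A$ which is divisible by every prime in $A$, and $m\in\cS(Zr/f,y)$ coprime to $r$. Then $s=fm/r$ lies in $\cS(Z,y)$, and $f\mid sr_A$, so that $f\in\mathcal C(s)$. Different choices give different $s$, because the reduced fraction $s/f=m/r$ determines $m$, $r$ and $A$.

Given $A$, there are at least $(U/2)^k/\prod_{p\in A}\log p$ choices of $r$. For each of them there are at least $S_A(Z/f)$ choices of $m$. Put $\theta=\log(X/f)$. By \eqref{eq:simplex}, the number of pairs $(r,m)$, divided by $S(X/f)$, is at least
\[
\Big(\frac U2\Big)^k\frac{n!}{(n-k)!}\,\frac{(\theta-3kU)^{n-k}}{(\theta+2y)^n}
\ge\Big(\frac{Un}{4\theta}\Big)^ke^{-3k\eta-2n/y}\ge\Big(\frac\eta{32}\Big)^k.
\]
There are $\binom{n_1}k\ge(n_1/k)^k$ sets $A$, and $\eta n_1/k\to\infty$. Hence $f$ occurs at least $e^{2k}S(X/f)$ times in \eqref{eq:upper}, and our part contributes $O(e^{-k}S(X))$ to \eqref{eq:goal}. Finally, $k\gg(\log\log\log x)^{4/3}$, so that $e^{-k}\log\log x=o(1)$. This proves \eqref{eq:goal}.
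\end{proof}

\section{Proof of Theorem \ref{thm:smooth}}\label{sec:proof1}

Fix $0<\epsilon<1$ and then a large integer $R$, and let $Q$ be large in terms of both. Put $K=\tau R$ and $J=\lceil(\log K)^{1/12}\rceil$.

Let $Z$ be $Q/R$ or $Q/(2R)$, and put $x=K\rho Z\log Z$. Lemma \ref{lem:grid} applies to every $s\in\cS^*(Z)$ with this $x$ and with $\kappa_0=3$. For $1\le j\le J$ we have $Q\le jx/J\le Q^2$, so Section \ref{sec:smooth} applies with $jx/J$ in place of $x$. The corresponding value of $X$ is $(1+o(1))jKZ/J$. Thus $\log(X/Z)\ge\frac12\log K$, and $S(X)\sim S(Q)$ by \eqref{eq:ratio}. Proposition \ref{prop:variance} therefore gives
\[
\sum_{s\in\cS^*(Z)}\sigma(jx/J;s)^2\ll S(Q)(\log K)^{-1/3}.
\]
By Lemma \ref{lem:grid} and the Cauchy--Schwarz inequality,
\[
\sum_{s\in\cS^*(Z)}D(s;K)\ll S(Q)(\log K)^{-1/12}\le\epsilon^3S(Q),
\]
provided that $R$ was chosen large enough.

By \eqref{eq:ratio}, all but $o(S(Q))$ moduli $q\in\cS(Q,y)$ are divisible by $W^2$. Since $2R\le y$, for such $q$ and every $r\in\mathcal R$ we have $q=rs$ with $s\in\cS^*(Q/R)\cup\cS^*(Q/(2R))$. Hence, by Proposition \ref{prop:split},
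\[
\sum_{q\in\cS(Q,y)}|F(q)-F_\infty|\le\sum_s\frac1{|\mathcal R|}\sum_{r\in\mathcal R}|F(rs)-F_\infty|+o(S(Q))\ll\epsilon S(Q).
\]
As $\epsilon$ is arbitrary, the theorem follows.\qed

\begin{proof}[Proof of Corollary \ref{cor:exp}]
Apply the theorem with $\ell=1$, $t_1=t$ and each $j_1\ge0$. By a diagonal argument, $\pi(N;q,a)$ converges in distribution to a Poisson variable of mean $t$ for $q$ outside a set of size $o(S(Q))$. This gives (1). It also gives (2), since all moments are bounded by \eqref{eq:moments}.

The difference $|\psi(N;q,a)/\log N-\pi(N;q,a)|$ has mean $o(1)$ by the prime number theorem. Its fourth moment is bounded by \eqref{eq:moments}, as higher prime powers occur in only $O(\sqrt N)$ classes, each of which has $O(\log q)$ members up to $N$. So its mean square is $o(1)$. By (2), we then have $V(N;q)=(t+o(1))\varphi(q)(\log q)^2$, which is (3).
\end{proof}

\section{Proof of Theorem \ref{thm:grh}}

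Here the following estimate takes the place of Proposition \ref{prop:variance}.

\begin{lemma}\label{lem:grh}
Assume GRH, and fix $K,C\ge1$. Let $Y\to\infty$ with $(\log q)^5\le CY$, and put $x=KY\varphi(q)\log(Yq)$. Then
\[
\frac1Y\sum_{m\le Y}\sigma(x;mq)^2\ll\frac1K+o(1).
\]
\end{lemma}

\begin{proof}
Let $b(l)$ be the sum of $v(f)$ over $f>1$ with $[f,q]=lq$. The left side is at most $\sum_{l\le Y}b(l)/l$. Under GRH, we have $c(\chi)\ll x^{-1/2}(\log x)^2$, so that $b(l)\ll l(\log x)^3/Y$. The terms with $l\le(\log x)^{3/2}$ thus contribute $O((\log x)^{9/2}/Y)=o(1)$.

Now let $L<l\le2L$ with $L\le Y$, and put $d=lq$, so that $d\le x$. Let $\Theta_l$ be the set of reduced fractions modulo $1$ whose denominator $g$ satisfies $[g,q]=d$. A character modulo $d$ of conductor $f$ is a linear combination of additive characters whose reduced denominators are multiples of $f$ dividing $d$ \cite[Theorem 9.12]{MV07}. If $[f,q]=d$, these frequencies lie in $\Theta_l$. So Bessel's inequality gives
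\[
b(l)\ll\frac{\varphi(d)}{d\,\Pi^2}\sum_{\alpha\in\Theta_l}\Big|\sum_{\sqrt x<p\le x}e^{2\pi i\alpha p}\Big|^2+\frac{\varphi(d)}{\Pi^2},
\]
where the last term allows for a prime factor of $d$ exceeding $\sqrt x$. The sets $\Theta_l$ are disjoint, and the points of their union are at least $1/(4L^2q)$ apart. By the large sieve inequality,
\[
\sum_{L<l\le2L}\frac{b(l)}l\ll\frac{\varphi(q)}q\cdot\frac{x+L^2q}{L\,\Pi}\ll\frac{\log x}L+\frac L{KY}.
\]
The lemma follows on summing over dyadic $L$ between $(\log x)^{3/2}$ and $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grh}]
Fix $0<\epsilon<1$ and a large integer $R$. Put $K=\tau R$, $Y=M/R$ and $x=KY\varphi(q)\log(Yq)$. All but $O(\epsilon Y)$ integers $m\le Y$ satisfy $\varphi(m)\ge\epsilon^2Y$. Since $\varphi(m)\varphi(q)\le\varphi(mq)\le m\varphi(q)$, Lemma \ref{lem:grid} applies to $s=mq$ for these $m$, with $\kappa_0=2\epsilon^{-2}$.

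Take $J=\lceil K^{1/5}\rceil$, and use Lemma \ref{lem:grh} with $jK/J$ in place of $K$. We find that $D(mq;K)$ has mean $O(\epsilon^{-2}K^{-1/5})+o(1)$ over these $m$. By Proposition \ref{prop:split}, for $R\ge R_1(\epsilon)$ and $M$ large in terms of $\epsilon$ and $R$,
\[
\sum_{r\in\mathcal R}\ \sum_{m\le M/R}|F(rmq)-F_\infty|\ll\epsilon M\sum_{r\in\mathcal R}\frac1r.
\]
Sum this over $R=2^iR_1$ with $0\le i<I$, where $I$ is fixed so that $\mathcal L:=\sum_{R_1<p\le2^IR_1}1/p\ge\epsilon^{-2}$. Let $\omega^*(m)$ count the prime factors of $m$ in this range. Then
\[
\sum_{m\le M}\omega^*(m)\,|F(mq)-F_\infty|\ll\epsilon M\mathcal L.
\]
By the Tur\'an--Kubilius inequality, $\sum_{m\le M}|\omega^*(m)-\mathcal L|\ll M\sqrt{\mathcal L}\le\epsilon M\mathcal L$. So we may replace $\omega^*(m)$ by $\mathcal L$, and the theorem follows.
\end{proof}

\section{Future work}

Our results fall short of the conditional ones in \cite{Le1} in three respects. First, we say nothing about any prescribed modulus, since both halves of the proof compare a modulus with many neighbours. Second, Theorem \ref{thm:smooth} gives the Gaussian law for $N_q(t;a)$ only when $t\to\infty$ sufficiently slowly. Third, we make no claim about the mean of $p(q,a)$, which would need tail bounds that convergence in distribution does not supply. It would also be interesting to treat a fixed set of primes, such as the moduli $2^a3^b5^c$.

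\end{document}
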